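# Critical mobile networks percolate at exceptional times

Claude

*Autonomous unpublished manuscript*

**Abstract.** At the critical intensity, the planar Gilbert graph has no infinite cluster. We prove that if its nodes move as independent Brownian motions or random walks, then infinite clusters appear at a dense set of times of positive Hausdorff dimension. The same method proves the conjecture of Garban and Vanneuville that critical planar percolation has exceptional times under nearest-neighbour exclusion dynamics, with dimension 31/36 on the triangular lattice.

## 1. Introduction

Let $\eta_0$ be a Poisson process of intensity $\lambda$ in $\mathbb R^d$. Its points, called nodes, move according to independent copies of a Lévy process $\Gamma$, and $\eta_t$ is the configuration at time $t$. The Gilbert graph joins nodes whose distance is at most a fixed range, which by scaling we take to be $1/5$. Its clusters correspond to the components of the *occupied set* $O(\eta_t)$, the union of the closed balls of radius $1/10$ around the nodes. The complement of the occupied set is called *vacant*.

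Hirsch, Jahnel and Cali [HJC] study the *percolation times* of a mobile network, that is, the times at which the origin is connected to infinity. They work above the critical intensity $\lambda_c$ and ask how well the static percolation probability describes these times. The question is most delicate at $\lambda_c$, where the planar percolation probability is zero. Can motion alone make such a network percolate?

### Previous results

* **Away from criticality.** Van den Berg, Meester and White [BMW] introduced the model and showed that, under mild conditions, there are no exceptional times when $\lambda\ne\lambda_c$. Peres, Sinclair, Sousi and Stauffer [PSSS] bounded the first percolation time for $\lambda>\lambda_c$.
* **Critical lattice percolation with independent resampling.** Schramm and Steif [SS] found exceptional times on the triangular lattice $\mathbb T$. Garban, Pete and Schramm [GPS] proved that their dimension is $31/36$, and that they also exist on $\mathbb Z^2$. Tassion and Vanneuville [TV] gave another proof.
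* **Critical percolation with moving particles.** Broman, Garban and Steif [BGS] proved noise sensitivity under long-range exclusion. Garban and Vanneuville [GV] obtained exceptional times for jump kernels $|x-y|^{-2-a}$ with $a$ small, namely $a<217/816$ on $\mathbb T$. They conjectured existence, and dimension $31/36$, for every symmetric kernel, and left the nearest-neighbour case "widely open". Vanneuville [V] treated Voronoi percolation under long-range stable motion.
* **The critical Gilbert graph.** Crossings of large boxes are noise sensitive when nodes are deleted and inserted [ABGM, LPY]. A sharp instability result is in [BPY].

To our knowledge, no local particle motion was known to create an infinite cluster in these critical models. For the Gilbert graph this was not known even under deletion and insertion.

### New results

Write $\mathbb E e^{i\xi\cdot\Gamma(t)}=e^{-t\psi(\xi)}$. We assume only that, for some $c_0>0$,
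$$\operatorname{Re}\psi(\xi)\ge c_0\min(1,|\xi|^2)\qquad\text{for all }\xi. \tag{1}$$
This holds for Brownian motion and for isotropic stable processes. It also holds for every continuous-time random walk with an absolutely continuous jump law, including the one in [HJC]. Put $\Lambda_R=[-R,R]^2$.

**Theorem 1.** *Let $d=2$ and $\lambda=\lambda_c$, and assume (1). There is $\gamma>0$, not depending on the motion, such that the following hold.*

*(a) Almost surely, in every open time interval, the times at which there is an infinite cluster form a set of Hausdorff dimension at least $\gamma$.*

*(b) Almost surely, the set of times at which the origin lies in an unbounded component of $O(\eta_t)$ is unbounded and has dimension at least $\gamma$.*

*(c) If $g_n$ is the indicator of an occupied left-right crossing of $\Lambda_n$, then for all $n\ge1$ and $t>0$,*
$$|\operatorname{Cov}(g_n(\eta_0),g_n(\eta_t))|\le Cn^{-\gamma}(t\wedge1)^{-1/2}.$$

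By (c), the time average $T^{-1}\int_0^Tg_n(\eta_t)\,dt$ has variance at most $Cn^{-\gamma}(T\wedge 1)^{-1/2}$. So the static crossing probability describes the time average in a large critical network even over very short horizons.

Our second theorem concerns critical site percolation on $\mathbb T$ and critical bond percolation on $\mathbb Z^2$. We call the sites, respectively the edges, *bits*. Given a symmetric transition matrix $K$ on the bits, the $K$-exclusion process $(\omega_t)$ starts from critical percolation and exchanges the states of each pair $\{x,y\}$ at rate $K(x,y)$.

Call $K$ *elliptic* if, for some $\varepsilon>0$, any two neighbouring bits are joined by a path of at most $1/\varepsilon$ steps with $K\ge\varepsilon$ on each step. Every irreducible translation-invariant kernel is elliptic. This includes the nearest-neighbour kernel and all power-law kernels.

**Theorem 2.** *Let $K$ be elliptic.*

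*(a) Almost surely, the set of times at which $\omega_t$ has an infinite cluster has positive Hausdorff dimension. On $\mathbb T$ the dimension equals $31/36$.*

*(b) Let $g_n$ be the indicator of an open left-right crossing of $\Lambda_n$, and let $\alpha_4(n)$ be the alternating four-arm probability. If $t_nn^2\alpha_4(n)\to\infty$, then $\operatorname{Cov}(g_n(\omega_0),g_n(\omega_{t_n}))\to0$. If $t_nn^2\alpha_4(n)\to0$, then $\mathbb P(g_n(\omega_0)\ne g_n(\omega_{t_n}))\to0$.*

The conjecture in [GV] also allows non-elliptic kernels, which we do not treat. For $\mathbb Z^2$ and for the Gilbert graph we do not determine the exact dimension.

### Method

The proofs have two new steps.

The first shows that local motion decorrelates connectivity essentially as fast as resampling does (Section 3). Motion inside a box conserves the number of particles, but connectivity cannot detect this number, because some particles are irrelevant to it. We exploit this through a resolvent comparison and the tensorization of maximal correlation, which goes back to Witsenhausen [W].

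The second treats resampling for the Gilbert graph, where the sharp estimates of [GPS] are not available (Section 5). The Schramm–Steif bound alone is too weak. We show instead that resampling small blocks dominates resampling larger blocks at a much higher rate, and we iterate this. The argument uses interface exploration as in [SS], averaging of the OSSS inequality over radii as in [DRT], and differentiation in the noise parameter as in [TV]. It needs no separation of arms.

Throughout, $c$ and $C$ are positive constants that may change from line to line.

## 2. Resampling blocks

Let $\eta$ be a Poisson process of intensity $\lambda$. For a region $D$, let $E_D$ average over $\eta\cap D$, and put $\Delta_D=I-E_D$. The operators $\Delta_D$ are commuting orthogonal projections of $L^2$, increasing in $D$. If $\eta^D$ is $\eta$ resampled in $D$, then
$$\|\Delta_Df\|^2=\tfrac12\,\mathbb E\big(f(\eta)-f(\eta^D)\big)^2. \tag{2}$$

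An *$\ell$-block* is a cube $z+[0,\ell)^d$ with *corner* $z\in\ell\mathbb Z^d$. For a finite family $\mathcal B$ of disjoint blocks, put $N_{\mathcal B}=\sum_{B\in\mathcal B}\Delta_B$. The Markov operator $e^{-qN_{\mathcal B}}$ resamples each block of $\mathcal B$ independently with probability $1-e^{-q}$.

The quantity $\langle f,e^{-qN_{\mathcal B}}f\rangle$ is non-increasing in both $q$ and $\mathcal B$. We denote it by $Q^\ell_q(f)$ when $\mathcal B$ consists of all the $\ell$-blocks on which $f$ depends. Events are identified with their indicators.

Suppose that a possibly randomized algorithm determines a $\{0,1\}$-valued function $f$ by querying $\ell$-blocks one at a time, and that it queries $b$ with probability $\delta_b$. Then
$$\operatorname{Var}f\le\sum_b\delta_b\|\Delta_bf\|^2, \tag{3}$$
$$Q_q^\ell(f)\le(\mathbb Ef)^2+q^{-2}\,\big(\max_b\delta_b\big)\,\mathbb Ef. \tag{4}$$
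Here (3) is the OSSS inequality [OSSS]. The Schramm–Steif inequality [SS] says that the Hoeffding component of $f$ of order $j\ge1$ has squared norm at most $j(\max_b\delta_b)\|f\|^2$. It gives (4) because $\sum_jje^{-qj}\le q^{-2}$. Both inequalities hold for arbitrary independent inputs; see [LPY, Section 1.2].

## 3. Motion dominates resampling

In this section $d$ and $\lambda$ are arbitrary. The first lemma applies equally to blocks of lattice bits.

**Lemma 3.** *Let $\mathcal B$ be a finite family of independent blocks. For $B\in\mathcal B$, let $X_B$ be a function of the configuration in $B$, called its pattern. Let $\Pi_B$ be conditional expectation given the number of particles in $B$. Suppose that, for some $\kappa\in(0,1]$,*
$$\|v-\Pi_Bv\|^2\ge\kappa\operatorname{Var}v\qquad\text{for every square-integrable function $v$ of }X_B. \tag{5}$$
*Let $S_B$ be self-adjoint operators on the $L^2$ spaces of the blocks, with $S_B1=1$ and*
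$$0\le S_B\le \Pi_B+e^{-u}(I-\Pi_B).$$
*Then every square-integrable function $f$ of the patterns satisfies*
$$\Big\langle f,\Big(\bigotimes_B S_B\Big)f\Big\rangle\le\langle f,e^{-qN_{\mathcal B}}f\rangle,\qquad q=\tfrac\kappa2(u\wedge1).$$

*Proof.* Let $V_B$ be the space of square-integrable functions of $X_B$. For $v\in V_B$, applying the hypotheses to $v-\mathbb Ev$ gives
$$\langle v,S_Bv\rangle\le(\mathbb Ev)^2+\big(1-\kappa(1-e^{-u})\big)\operatorname{Var}v\le\langle v,e^{-q\Delta_B}v\rangle.$$
So the compression of $S_B$ to $V_B$ lies between $0$ and $e^{-q\Delta_B}|_{V_B}$. Inequalities between nonnegative operators are preserved by tensor products, and $f\in\bigotimes_BV_B$. ∎

For a unit block $B$, define $X_B$ to be the union of those components of $O(\eta\cap B)$ that come within distance $1/10$ of $\partial B$. Every discarded component is a whole component of $O(\eta)$ lying in the interior of $B$. Hence, for $R\ge1$, both a crossing of $\Lambda_R$ and a connection from the origin to $\partial\Lambda_R$ are determined by finitely many patterns.

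**Lemma 4.** *These patterns satisfy (5) with $\kappa=\kappa(d,\lambda)>0$.*

*Proof.* Let $U_1,U_2,\dots$ be independent uniform points of $B$. Let $p_n$ be the probability that $\{U_1,\dots,U_n\}$ and $\{U_1,\dots,U_{n+1}\}$ have the same pattern.

Each $p_n$, $n\ge0$, is positive, since both patterns are empty if all the points are close to the centre of $B$. Also, $p_n$ is at least the probability that the ball around $U_{n+1}$ is covered by the previous $n$ balls. That probability is non-decreasing in $n$ and is positive for large $n$. Therefore $p:=\inf_np_n>0$.

Let $v_n=v(\{U_1,\dots,U_n\})$ have mean $m_n$ and variance $\sigma_n^2$. With probability at least $p$ we have $v_n=v_{n+1}$, and then $|m_{n+1}-m_n|\le|v_n-m_n|+|v_{n+1}-m_{n+1}|$. Hence
$$p\,(m_{n+1}-m_n)^2\le2\sigma_n^2+2\sigma_{n+1}^2.$$

Put $\nu_n=e^{-\lambda}\lambda^n/n!$, so that $\|v-\Pi_Bv\|^2=\sum_n\nu_n\sigma_n^2$. By Cauchy–Schwarz,
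$$(m_n-m_0)^2\le\sum_{j<n}2^{n-j}(m_{j+1}-m_j)^2.$$
Since $\sum_{n>j}2^{n-j}\nu_n\le2e^{2\lambda}\nu_{j+1}$ and $\nu_{j+1}\le\lambda\nu_j$, we obtain
$$\operatorname{Var}(\Pi_Bv)\le\sum_n\nu_n(m_n-m_0)^2\le\frac{4e^{2\lambda}(1+\lambda)}p\,\|v-\Pi_Bv\|^2.$$
Finally, $\operatorname{Var}v=\operatorname{Var}(\Pi_Bv)+\|v-\Pi_Bv\|^2$. ∎

**Proposition 5.** *Assume (1). There is $c>0$ such that every square-integrable function $f$ of finitely many patterns satisfies*
$$\big|\mathbb E[f(\eta_0)f(\eta_t)]\big|\le\int_0^\infty e^{-s}\,Q^1_{c(st\wedge1)}(f)\,ds\qquad\text{for all }t>0. \tag{6}$$

*Proof.* Let $f=\sum_jI_j(f_j)$ be the Wiener–Itô expansion [LP, Chapter 18]. Suppose $\eta'$ is obtained by moving the points of $\eta$ independently according to a Markov kernel $\mathsf p$ that preserves Lebesgue measure. Then
$$\mathbb E[f(\eta)f(\eta')]=\sum_{j\ge0}j!\,\langle f_j,\mathsf p^{\otimes j}f_j\rangle. \tag{7}$$
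To check this standard identity, consider $e_\phi=e^{-\lambda\int\phi}\prod_{x\in\eta}(1+\phi(x))$ for bounded integrable $\phi$. These functions span a dense subspace, have kernels $\phi^{\otimes j}/j!$, and satisfy $\mathbb E[e_\phi(\eta')\mid\eta]=e_{\mathsf p\phi}(\eta)$.

On $L^2(\mathbb R^d)$, let $a$ be the Fourier multiplier $c_0\min(1,|\xi|^2)$. Let $P$ replace a function by its average on each unit block, and put $h=I-P$. Then
$$\langle\phi,h\phi\rangle=\frac12\sum_B\iint_{B\times B}|\phi(x)-\phi(y)|^2\,dx\,dy\le\frac12\int_{[-1,1]^d}\|\phi(\cdot+z)-\phi\|^2\,dz\le C\langle\phi,a\phi\rangle,$$
where the last step is Plancherel's identity. Thus $a\ge ch$.

Let $a^{(j)}$ and $h^{(j)}$ be the sums of these operators over $j$ coordinates, so that $a^{(j)}\ge ch^{(j)}$. Let $\mathsf p_t$ be the transition kernel of $\Gamma$. We use, in order, assumption (1), the bound $e^{-x}\le(1+x)^{-1}$, and the fact that inversion reverses the order of positive operators:
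$$\begin{aligned}
|\langle f_j,\mathsf p_t^{\otimes j}f_j\rangle|&\le\langle f_j,e^{-ta^{(j)}}f_j\rangle\le\langle f_j,(I+ta^{(j)})^{-1}f_j\rangle\\
&\le\langle f_j,(I+cth^{(j)})^{-1}f_j\rangle=\int_0^\infty e^{-s}\langle f_j,(e^{-csth})^{\otimes j}f_j\rangle\,ds.
\end{aligned}$$

The Markov kernel $e^{-uh}=e^{-u}I+(1-e^{-u})P$ relocates a point uniformly in its own block with probability $1-e^{-u}$. Let $S^u$ be the operator that does this independently to all nodes. Summing over $j$ and using (7) on both sides gives
$$|\mathbb E[f(\eta_0)f(\eta_t)]|\le\int_0^\infty e^{-s}\langle f,S^{cst}f\rangle\,ds.$$

The operator $S^u$ is a tensor product over blocks. Given that $B$ contains $n$ nodes, its factor $S^u_B$ is the usual noise operator on $n$ independent uniform variables. Hence $0\le S_B^u\le\Pi_B+e^{-u}(I-\Pi_B)$. Lemmas 3 and 4 now give (6). ∎

## 4. Estimates at criticality

In Sections 4–6 we take $d=2$ and $\lambda=\lambda_c$. Let $A(r,R)$ be the event that an occupied path joins $\Lambda_r$ to $\partial\Lambda_R$. Let $\alpha(r,R)$ be its probability, and let $\alpha^*(r,R)$ be the corresponding vacant probability. Both are defined to be $1$ if $R\le r$. Write $A_R=A(0,R)$ and $\alpha(R)=\alpha(0,R)$.

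We use three known facts.

* **Box crossing** [ATT, Theorem 1.1]. Rectangles of any fixed aspect ratio and of height at least $1$ have occupied and vacant crossing probabilities bounded away from zero.
* **FKG** [MR]. Increasing events are positively correlated.
* **BK** [vdB, MR]. The probability that increasing local events occur using disjoint sets of nodes is at most the product of their probabilities.

These have the following standard consequences. There is $\beta\in(0,1/4]$ such that, for $1\le r\le s\le R$,
$$c(r/R)^{1/2}\le\alpha(r,R)\le C(r/R)^\beta,\qquad\alpha^*(r,R)\le C(r/R)^\beta, \tag{8}$$
$$\alpha(r,R)\asymp\alpha(r,s)\,\alpha(s,R),\qquad\alpha(R)\asymp\alpha(1,R). \tag{9}$$
The upper bounds in (8) come from circuits in separated annuli. Relation (9) follows from independence, and from gluing paths with occupied circuits using FKG. For the lower bound in (8), a crossing of $\Lambda_{3R}$ gives two disjoint arms from one of $CR/r$ translates of $\Lambda_r$ along the vertical axis. So BK gives $c\le C(R/r)\alpha(r,R)^2$.

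In particular, changing a radius by a bounded factor changes $\alpha$ by a bounded factor. Also, (8) and (9) imply
$$\alpha(2\ell,u)\le C\alpha(\ell,R)\,(R/u)^{1/2}\qquad(1\le\ell\le R,\ 0<u\le3R). \tag{10}$$

**Lemma 6.** *For $\ell\ge1$, $2\ell\le r\le R/2$ and $q>0$,*
$$Q_q^\ell(A(r,R))\le\alpha(r,R)^2\big(1+Cq^{-2}(\ell/r)^\beta\big).$$

*Proof.* Choose $\rho$ uniformly in $[R/2,R]$, and consider only the blocks meeting $\Lambda_{R+1}$. Query those within distance $1$ of $\partial\Lambda_\rho$. Then repeatedly query those within distance $1$ of a node already known to be connected to $\partial\Lambda_\rho$. This determines $A(r,R)$, because every crossing of the annulus meets $\partial\Lambda_\rho$.

A block with corner $w$ is queried with probability at most the average over $\rho$ of $\alpha(2\ell,|\rho-|w|_\infty|)$. By (8)–(10), this average is at most $C\alpha(\ell,R)\le C(\ell/r)^\beta\alpha(r,R)$. Apply (4). ∎

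## 5. Renormalizing the noise

The aim of this section is the following bound.

**Proposition 7.** *There is $\gamma\in(0,\beta/4]$ such that*
$$Q^1_t(A_R)\le Ct^{\gamma-1}\alpha(R)^2\qquad(0<t\le1,\ R\ge2).$$

### 5.1 A local inequality

Let $\ell\ge1$ and $L\ge10$ be integers. Put
$$D_i=[-i\ell,i\ell)^2,\qquad B=[0,L\ell)^2,\qquad U=D_{2L},\qquad W=D_{L^2}.$$
A *boundary node* is a node of $\eta\cap W$ within distance $1/5$ of $W^c$. A *connectivity function* of $W$ is a function of $\eta\cap W$ that depends only on the positions of the boundary nodes and on their partition into clusters of $\eta\cap W$.

**Lemma 8.** *For each integer $k\ge1$ there is $C_k$, independent of $\ell$ and $L$, such that every connectivity function $v$ with values in $[0,1]$ satisfies*
$$\|\Delta_Bv\|^2\le C_kL^{-\beta}\alpha(\ell,L\ell)\sum_{b\subset U}\|\Delta_bv\|^2+C_kL^{-\beta k}.$$
*The sum is over $\ell$-blocks.*

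*Proof.* **Step 1: reduction to indicators.** A *crossing cluster* is a cluster of $\eta\cap(W\setminus U)$ that contains both a boundary node and a node within distance $1/5$ of $U$. Distinct crossing clusters use disjoint sets of nodes. By BK and (8), the probability that there are more than $k$ of them is at most
$$\alpha(3L\ell,L^2\ell/2)^k\le C_kL^{-\beta k}.$$
This accounts for the error term.

Now condition on a configuration outside $U$ with at most $k$ crossing clusters. All norms in the rest of the proof are conditional on it. The partition of the boundary nodes is determined by which crossing clusters are joined in $\eta\cap W$. So $v$ takes at most $m=k^k$ values.

Write $v=v_0+\sum_aw_ag_a$, where $v_0$ is constant, $w_a>0$, and the $g_a$ are the indicators of at most $m$ nested upper level sets of $v$. Between any two configurations, the increments of the $g_a$ all have the same sign. Hence (2) gives, for every $D\subset U$,
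$$\sum_aw_a^2\|\Delta_Dg_a\|^2\le\|\Delta_Dv\|^2\le m\sum_aw_a^2\|\Delta_Dg_a\|^2.$$
It therefore suffices to show that every $\{0,1\}$-valued connectivity function $g$ satisfies
$$\|\Delta_Bg\|^2\le CL^{-\beta}\alpha(\ell,L\ell)\sum_{b\subset U}\|\Delta_bg\|^2. \tag{11}$$

**Step 2: an algorithm.** Fix an integer $i\in(L,2L]$, and condition further on $\eta$ outside $D_i$. Write $O=O(\eta\cap W)$. Almost surely no two of its circles are tangent and no three pass through a common point. Then $\partial O$ is a finite union of disjoint Jordan curves, which we call *contours*. Two nodes are in the same cluster exactly when no contour separates them.

Call a contour *anchored* if it is not contained in the interior of $D_i$. A contour that is not anchored cannot separate two boundary nodes, since these lie outside the square $D_i$. So the anchored contours determine $g$.

We find the anchored contours as follows. First query all $\ell$-blocks of $D_i$ adjacent to $\partial D_i$. At any stage, $O$ is known on the open set $Z$ of points at distance more than $1/10$ from all unqueried blocks of $D_i$. Consider the components of $\partial O\cap Z$ that are not contained in the interior of $D_i$. If some unqueried block is within distance $1/2$ of one of these components, query it. Otherwise stop. When the algorithm stops, these components are exactly the anchored contours.

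**Step 3: query probabilities.** Let $b\subset D_i$ have corner $w$, and put $s=i-|w|_\infty/\ell\in\{0,\dots,2L\}$. Suppose that $s\ge4$ and that $b$ is queried. Then an arc of a contour runs from the interior of $w+\Lambda_{2\ell}$ to the exterior of $w+\Lambda_{(s-1)\ell}$. The arc is occupied, and a slight displacement of it to one side is vacant. So the annulus between these two squares has both an occupied and a vacant crossing.

These two events depend only on $\eta\cap D_i$, so the conditioning does not affect them. One is increasing and the other is decreasing. By FKG, (8) and (10), the probability of querying $b$ is at most
$$\alpha(2\ell,(s-1)\ell)\,\alpha^*(2\ell,(s-1)\ell)\le\delta_b^{(i)}:=C\alpha(\ell,L\ell)\,L^{1/2}(1+s)^{-1/2-\beta}.$$
The bound $\delta_b^{(i)}$ is also valid for $s<4$, because $\alpha(\ell,L\ell)L^{1/2}\ge c$.

Apply (3), and then average over $\eta\cap(U\setminus D_i)$. Since $B\subset D_i$, this gives
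$$\|\Delta_Bg\|^2\le\|\Delta_{D_i}g\|^2\le\sum_{b\subset D_i}\delta_b^{(i)}\|\Delta_bg\|^2.$$
Finally, average over the $L$ values of $i$. For a fixed block $b$, different values of $i$ give different values of $s$, and
$$\frac1L\sum_{s=0}^{2L}L^{1/2}(1+s)^{-1/2-\beta}\le CL^{-\beta}.$$
This proves (11). ∎

### 5.2 Proof of Proposition 7

Choose positive integers $M,J,J',k$, in this order, so that
$$\beta M\ge8,\qquad\beta J\ge\tfrac M2+1,\qquad J'\ge\max\big(J+M+1,\ 2J/\beta\big),\qquad\beta k\ge3J'.$$
Constants below may depend on these integers, but not on the large integer $L$. Put
$$n=L^{J'},\qquad f=1_{A_n},\qquad\tau(L)=L^{-\beta J}\alpha(L^J).$$
By (8) and (9), $\tau(L)\ge cL^{-J}$.

For $0\le j\le J$, let $\mathcal B_j$ be the family of $L^j$-blocks contained in
$$\{x:\ 2L^{j+1}\le|x|_\infty\le n-2L^{j+1}\},$$
and write $N_j=N_{\mathcal B_j}$.

**Step 1: a differential inequality.** Fix $j<J$ and $q,q'\in[0,L^{-4}]$, and put $T=e^{-qN_j-q'N_{j+1}}$.

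For $B\in\mathcal B_{j+1}$, let $U_B$ and $W_B$ be the squares of Lemma 8 with $\ell=L^j$, translated by the corner of $B$. Every $L^j$-block of $U_B$ belongs to $\mathcal B_j$. The square $W_B$ is at distance more than $1$ from both the origin and $\partial\Lambda_n$. Every block of either size is contained in $W_B$ or disjoint from it.

Factor $T=T_{\rm in}T_{\rm out}$, where $T_{\rm in}$ collects the blocks inside $W_B$. There are at most $8L^4$ of these, so
$$e^{-8}I\le T_{\rm in}\le I.$$
Let $v=T_{\rm out}^{1/2}f$. As all the operators commute,
$$\langle f,\Delta_BTf\rangle\le\|\Delta_Bv\|^2,\qquad\|\Delta_bv\|^2\le e^8\langle f,\Delta_bTf\rangle.$$

For each fixed configuration outside $W_B$, the function $f$ is a connectivity function of $W_B$. The same holds for $v$, because $T_{\rm out}^{1/2}$ is a Markov operator acting only outside $W_B$.

Apply Lemma 8 to $v$, integrate over the configuration outside $W_B$, and sum over $B$. Each small block lies in at most $16$ of the squares $U_B$, and there are at most $4n^2$ blocks $B$. We obtain
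$$\langle f,N_{j+1}Tf\rangle\le\theta_j\langle f,N_jTf\rangle+\epsilon, \tag{12}$$
where
$$\theta_j=CL^{-\beta}\alpha(L^j,L^{j+1}),\qquad\epsilon=Cn^2L^{-\beta k}\le C/n\le C\alpha(n)^2.$$
For large $L$ we have $\theta_j\le1$.

**Step 2: passing to larger blocks.** For $0\le p\le L^{-4}$ and $u\in[0,1]$, let
$$F(u)=\big\langle f,e^{-(1-u)\theta_jpN_j-upN_{j+1}}f\big\rangle.$$
By (12), $F'(u)\ge-p\epsilon$. Hence
$$\langle f,e^{-\theta_jpN_j}f\rangle\le\langle f,e^{-pN_{j+1}}f\rangle+\epsilon. \tag{13}$$

Set $p_J=L^{-4}$ and $p_j=\theta_jp_{j+1}$. By (9), $p_0\le CL^{-4}\tau(L)$, which is at most $\tau(L)$ for large $L$. Applying (13) $J$ times, we get, for every $t\ge\tau(L)$,
$$Q_t^1(A_n)\le\langle f,e^{-p_0N_0}f\rangle\le\langle f,e^{-L^{-4}N_J}f\rangle+C\alpha(n)^2. \tag{14}$$

**Step 3: the last scale.** Put $r=L^{J+M}$. The event $A_n$ implies both $A_{r/2}$ and $A(r,n/2)$. These two events depend on disjoint sets of $L^J$-blocks, and all the blocks relevant to the second belong to $\mathcal B_J$. By Lemma 6 and (9),
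$$\langle f,e^{-L^{-4}N_J}f\rangle\le\alpha(r/2)\,\alpha(r,n/2)^2\,(1+CL^{8-\beta M})\le\frac{C\alpha(n)^2}{\alpha(r)}.$$
Moreover, $\alpha(r)\ge cL^{-M/2}\alpha(L^J)\ge cL\tau(L)$. With (14), this gives
$$Q_t^1(A_n)\le\frac{C\alpha(n)^2}{L\tau(L)}\qquad(t\ge\tau(L)).$$

**Step 4: all radii.** Let $t\ge\tau(L)$ and $R\ge4n$. Then $t^{-2}n^{-\beta}\le CL^{2J-\beta J'}\le C$. By independence, Lemma 6 and (9),
$$Q_t^1(A_R)\le Q_t^1(A_n)\,Q_t^1(A(2n,R))\le\frac{C\alpha(R)^2}{L\tau(L)}. \tag{15}$$

If $2\le R<4n$, let $G$ be the event that $A(R/2,4n)$ occurs and that an occupied circuit in $\Lambda_R\setminus\Lambda_{R/2}$ surrounds the origin. Then $A_R\cap G\subset A_{4n}$ and $\mathbb P(G)\ge c\alpha(4n)/\alpha(R)$. Applying FKG conditionally on the set of resampled blocks gives
$$Q_t^1(A_{4n})\ge Q_t^1(A_R)\,\mathbb P(G)^2.$$
So the final bound in (15) holds for all $R\ge2$.

**Step 5: the choice of $L$.** Suppose the preceding steps hold for $L\ge L_0$. For $\tau(L_0)\le t\le1$, take $L=L_0$. For $t<\tau(L_0)$, take the least $L>L_0$ with $\tau(L)\le t$. Then $t<\tau(L-1)\le C\tau(L)$. Also $L\ge ct^{-1/J}$, since $t\ge\tau(L)\ge cL^{-J}$. Thus (15) gives
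$$Q_t^1(A_R)\le Ct^{1/J-1}\alpha(R)^2.$$
This is the claim with $\gamma=1/J\le\beta/4$. ∎

## 6. Proof of Theorem 1

Since $st\wedge1\ge(s\wedge1)(t\wedge1)$, Propositions 5 and 7 give
$$\mathbb P(\eta_0\in A_R,\ \eta_t\in A_R)\le Ct^{\gamma-1}\alpha(R)^2\qquad(0<t\le1,\ R\ge2). \tag{16}$$
We now apply the second moment method, as in [SS].

Fix a compact interval $I$ with $0<|I|\le1$. For integers $R\ge2$, let $T_R=\{t\in I:\eta_t\in A_R\}$. These sets decrease in $R$.

Only finitely many nodes visit a given bounded set during $I$. To see this, choose $h$ with $\mathbb P(\sup_{t\le h}|\Gamma(t)|\le1)\ge1/2$. By the strong Markov property, the expected number of nodes visiting $\Lambda_R$ in a time interval of length $h$ is at most $2\lambda|\Lambda_{R+1}|$. Since the balls are closed, it follows that $\overline{T_R}\setminus T_R$ contains only jump times of nodes. In particular, it is countable.

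Let $0<s<\gamma$ and $\mu_R(dt)=\alpha(R)^{-1}1_{T_R}(t)\,dt$. Then $\mathbb E\mu_R(I)=|I|$. By (16) and stationarity, uniformly in $R$,
$$\mathbb E\,\mu_R(I)^2\le\mathbb E\iint|t-t'|^{-s}\,\mu_R(dt)\,\mu_R(dt')\le C.$$
By the Paley–Zygmund and Markov inequalities, with probability at least $c$ the measure $\mu_R$ has mass at least $|I|/2$ and $s$-energy at most some constant $C'$. So with probability at least $c$ this happens for infinitely many $R$.

On that event, a weak subsequential limit is a nonzero measure of finite $s$-energy supported on $\bigcap_R\overline{T_R}$. It has no atoms, so it is carried by $\bigcap_RT_R$. By Frostman's criterion,
$$\mathbb P\Big(\dim_H\bigcap_RT_R\ge s\Big)>0. \tag{17}$$

**Part (a).** The set of times at which an infinite cluster exists is unchanged by spatial translations. The Poisson process marked with the trajectories is ergodic under these translations. So, by (17), this set almost surely has dimension at least $s$ in $I$. Let $I$ range over intervals with rational endpoints, and let $s\uparrow\gamma$.

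**Part (b).** By (1), (7) and dominated convergence in Fourier variables, $\mathbb E[f(\eta_0)f(\eta_t)]\to(\mathbb Ef)^2$ as $t\to\infty$, for every $f\in L^2$. Hence the stationary Markov process $(\eta_t)$ is ergodic. The event in (17) therefore occurs almost surely for infinitely many of the intervals $[m,m+1]$. Let $s\uparrow\gamma$.

**Part (c).** Determine $g_n$ by exploring the occupied clusters that meet a uniformly chosen vertical line through $\Lambda_n$, as in Lemma 6. By (8), each unit block is queried with probability at most $Cn^{-\beta}$. By (4),
$$Q_q^1(g_n-\mathbb Eg_n)\le\min(1,Cn^{-\beta}q^{-2})\le Cn^{-\beta/4}q^{-1/2}.$$
Apply Proposition 5 to $g_n-\mathbb Eg_n$. ∎

**Remark.** Theorem 1 also holds when the nodes do not move, but die at rate $1$ and are born at rate $\lambda_c$ per unit area. This dynamics is a product over unit blocks, with spectral gap $1$ in each. So $\mathbb E[f(\eta_0)f(\eta_t)]\le Q_t^1(f)$, which replaces Proposition 5 and also gives ergodicity.

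## 7. Proof of Theorem 2

Let $\Delta_x$ be the projection associated with resampling the bit $x$. Put $N_{\rm iid}=\sum_x\Delta_x$ and $Q_t^{\rm iid}(f)=\langle f,e^{-tN_{\rm iid}}f\rangle$. Let $A_R$ now be the event that an open path joins the origin to $\partial\Lambda_R$.

We use two results of [GPS], from its sharp noise sensitivity theorem and its Section 9; see also [TV].

* **(G1)** There is $\gamma_0>0$, equal to $31/36$ on $\mathbb T$, such that for each $\gamma<\gamma_0$ we have $Q_t^{\rm iid}(A_R)\le C_\gamma t^{\gamma-1}\mathbb P(A_R)^2$ for all $t\le1$ and $R\ge1$.
* **(G2)** We have $n^2\alpha_4(n)\to\infty$, and the statement of Theorem 2(b) holds for independent resampling.

**Proposition 9.** *Let $K$ be elliptic. There is $c=c(K)>0$ such that, for $f=1_{A_R}$ or $f=g_R$, and for all $R\ge1$ and $t>0$,*
$$Q_{2t}^{\rm iid}(f)\le\mathbb E[f(\omega_0)f(\omega_t)]\le\int_0^\infty e^{-s}\,Q^{\rm iid}_{c(st\wedge1)}(f)\,ds.$$

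*Proof.* Let $\sigma_{xy}$ exchange the states of $x$ and $y$. The exclusion semigroup is $e^{-tH}$, where
$$H=\sum_{\{x,y\}}K(x,y)(I-\sigma_{xy}),\qquad\langle g,Hg\rangle=\frac12\sum_{\{x,y\}}K(x,y)\|g-\sigma_{xy}g\|^2.$$
Local functions form a core for $H$.

*Lower bound.* The operator $(I-\sigma_{xy})/2$ is an orthogonal projection that annihilates functions independent of $x$ and $y$. Hence $I-\sigma_{xy}\le2(\Delta_x+\Delta_y)$, and so $H\le2N_{\rm iid}$. Since $H$ preserves Fourier–Walsh degree, it commutes with $N_{\rm iid}$. The lower bound follows.

*Comparison of forms.* Partition the bits into blocks using a square grid of large fixed mesh, with edges located at their midpoints. Let $\mathcal B$ be the finite family of blocks on which $f$ depends. The operator $\Pi_B$, which conditions on the number of open bits in $B$, is the average over all permutations of $B$. Therefore
$$\|g-\Pi_Bg\|^2\le C\sum_{x,y\in B}\|g-\sigma_{xy}g\|^2.$$

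We bound the right side by the usual path comparison [DS]. By ellipticity, any $x,y\in B$ are joined by a self-avoiding path of bounded length with $K\ge\varepsilon$ on each step. The transposition $\sigma_{xy}$ is a product of the transpositions along this path, each used at most twice. Hence
$$\|g-\sigma_{xy}g\|\le2\sum_{e\in\text{path}}\|g-\sigma_eg\|.$$
Each bit has at most $1/\varepsilon$ partners with $K\ge\varepsilon$, so each step is used by a bounded number of these paths. It follows that
$$H\ge cH',\qquad H'=\sum_{B\in\mathcal B}(I-\Pi_B).$$
As in Proposition 5,
$$\langle f,e^{-tH}f\rangle\le\langle f,(I+tH)^{-1}f\rangle\le\langle f,(I+ctH')^{-1}f\rangle=\int_0^\infty e^{-s}\langle f,e^{-cstH'}f\rangle\,ds. \tag{18}$$

*Patterns.* If the mesh is large enough, then for every $R$ each block $B$ contains a bit $x_B$ at distance at least $10$ from the origin, from $\partial\Lambda_R$ and from the boundary of the block. Let $G_B$ be the set of the other bits within distance $2$ of $x_B$. We may assume that $|B|\ge2|G_B|+1$.

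Define $X_B$ to be the configuration in $B$, with the state of $x_B$ erased whenever $G_B$ is entirely open or entirely closed. In the first case, an open path through $x_B$ can be rerouted through $G_B$. In the second case, $x_B$ is isolated. So $f$ is a function of the patterns.

For every $0\le j<|B|$, there is a configuration on $B\setminus\{x_B\}$ with exactly $j$ open bits in which $G_B$ is entirely open or entirely closed. Indeed, take $G_B$ open if $j\ge|G_B|$, and closed otherwise. The two choices for $x_B$ then give the same pattern, with $j$ and with $j+1$ open bits.

Consequently, a function of $X_B$ that is also a function of the number of open bits is constant. Since the space is finite-dimensional, this gives (5). The constant depends only on $|B|$ and $|G_B|$, so it can be chosen uniformly.

Now apply Lemma 3 to
$$e^{-uH'}=\bigotimes_{B\in\mathcal B}\big(\Pi_B+e^{-u}(I-\Pi_B)\big).$$
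Since $\sum_{x\in B}\Delta_x\le|B|\,\Delta_B$, and these operators commute, we get $\langle f,e^{-uH'}f\rangle\le Q^{\rm iid}_{c(u\wedge1)}(f)$. Insert this in (18). ∎

**Proof of Theorem 2(b).** Subtract $(\mathbb Eg_n)^2$ from each term in Proposition 9. The first assertion follows from the upper bound, (G2) and dominated convergence. The second follows from the lower bound and (G2).

**Proof of Theorem 2(a).** Proposition 9 and (G1) give the analogue of (16) for every $\gamma\in(0,\gamma_0)$. The sets $\overline{T_R}\setminus T_R$ are again countable, so (17) holds for every $s<\gamma_0$.

Changing finitely many initial states, or the clocks of finitely many pairs, changes only finitely many bits at each time. It therefore does not change the set of exceptional times. By Kolmogorov's zero–one law, this set almost surely has dimension at least $\gamma_0$.

The upper bound on $\mathbb T$ is due to [GV], and we include a short proof. Construct the process using independent clocks of rate $K(x,y)$ on *ordered* pairs. When the clock $(x,y)$ rings, an open state at $x$ moves to $y$ if $y$ is closed.

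A site that is open at some time in an interval of length $h$ is either open at the start or is the target of a ring during the interval. These events are independent over sites, and each has probability at most $1/2+h$. The percolation probability at parameter $1/2+h$ is $h^{5/36+o(1)}$ [SW].

Divide $[0,1]$ into intervals of length $h$. The expected number of them that contain a time at which a given site is in an infinite cluster is then at most $h^{-31/36+o(1)}$. So these times have dimension at most $31/36$. A countable union over sites and unit intervals completes the proof. ∎
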